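\documentclass[11pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\Et{\mathbf{E}}
\newcommand\Pt{\mathbf{P}}
\newcommand\ee{\mathsf{e}}
\newcommand\rt{\text{\o}}
\newcommand\LL{\mathcal{L}}
\newcommand\eps{\varepsilon}
\newcommand\dd{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\artanh}{artanh}

\title{Magnetization of the XY and Heisenberg models on a sparse random graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the classical XY and Heisenberg ferromagnets on graphs that converge
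locally to a Galton--Watson tree with finite mean, such as sparse
Erd\H{o}s--R\'enyi graphs. We prove the Bethe formula for the free energy at
every temperature, locate the critical point, and show that the spontaneous
magnetization vanishes there. When the offspring law has a third moment or a
power tail, we obtain the critical exponents of the magnetization and their
amplitudes.

We also show that the local magnetization, divided by its mean, tends at the
critical point to the limit of the Galton--Watson martingale. The proof traps the
cavity recursion, which acts on functions, between two multiples of a nonlinear
conductance. This conductance is then controlled in the convex order.

\medskip
\noindent\textbf{Keywords.} XY model, Heisenberg model, random graphs,
Galton--Watson trees, convex order.

\noindent\textbf{2020 Mathematics Subject Classification.} 82B20, 82B27, 60J80,
05C80, 60E15.
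\end{abstract}

\section{Introduction}

The cavity method predicts that a ferromagnet on a sparse random graph can be
solved by a recursion on the tree that describes the graph locally. For the Ising
model, this was proved by Dembo and Montanari (\cite{DM}). Dommers, Giardin\`a and
van der Hofstad (\cite{DGH}) then found the critical exponents of the
magnetization, which depend on the tail of the degrees. See \cite{DMS} for other
models with finitely many spin values, and \cite{PrSl} for recent work at the
critical point.

The same predictions have been made for spins with a \emph{continuous} symmetry:
see \cite{Coolen,Skantzos} for the cavity equations and the critical temperature,
and \cite{GDM} for a Landau theory of the exponents. To our knowledge, they have
remained unproved. The arguments for the Ising model use a monotone recursion on a
single real number, together with the Griffiths and GHS inequalities. For
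continuous spins the recursion acts on probability densities, and these arguments
do not carry over.

In this paper, we prove the predictions for the XY model and the classical
Heisenberg model. Our guide is Rousselin's study (\cite{Rou}) of the conductance
of a weighted Galton--Watson tree. Its key idea, which builds on \cite{HuShi,Hu},
is that the solution of a concave recursion, once divided by its mean, is smaller
in the convex order than the martingale that solves the linearized recursion.

\subsection{Magnetization of a tree}

Let $N=2$ (XY model) or $N=3$ (Heisenberg model). Write $S$ for the unit sphere of
$\R^N$ and $\dd\sigma$ for the uniform probability on $S$, and fix $\ee\in S$. On a
finite graph $G=(V,E)$, at inverse temperature $\beta>0$ and in a field $B\geq0$,
the partition function is
\[
  Z_G=\int_{S^V}\exp\Big(\beta\sum_{xy\in E}\sigma_x\cdot\sigma_y
  +B\sum_{x\in V}\sigma_x\cdot\ee\Big)\prod_{x\in V}\dd\sigma_x .
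\]
We denote the Gibbs expectation by $\langle\cdot\rangle_G$.

We put $t=\sigma\cdot\ee$ and regard functions of $t$ as functions on $S$.
Integrals are taken against $\dd\sigma$ unless another measure is shown. Let
\[
  Kf(\sigma)=\int e^{\beta\sigma\cdot\tau}f(\tau)\dd\tau .
\]
Let $T$ be a finite tree with root $\rt$, and let $T[x]$ be the subtree of
descendants of a vertex $x$. The density $f_T$ of $\sigma_\rt$ is a function of
$t$. If the children of the root are $1,\dots,\nu$, then
\begin{equation}\label{eq:cavity}
  f_T(t)\ \propto\ e^{Bt}\prod_{i=1}^{\nu}Kf_{T[i]}(t).
\end{equation}
This is the \emph{cavity recursion}. Its linearization involves
\[
  \zeta(r)=\int e^{rt},\qquad
  \rho(r)=\frac{\zeta'(r)}{\zeta(r)}=\frac{I_{N/2}(r)}{I_{N/2-1}(r)}
  =\frac rN-\frac{r^3}{N^2(N+2)}+O(r^5),
\]
where $I_a$ is the modified Bessel function. The function $\rho$ is odd and
increases to $1$. We abbreviate
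\[
  \rho=\rho(\beta),\qquad \rho_j=I_{N/2-1+j}(\beta)/I_{N/2-1}(\beta).
\]

Pemantle and Steif (\cite{PS}) proved that on a tree of bounded degree, the
threshold for a \emph{robust} phase transition is reached when $\rho$ is the
inverse of the branching number. This threshold also appears in recent sampling
algorithms for the XY model (\cite{Miao}). It does not by itself locate the
transition on a finite graph, where one cannot choose the boundary condition seen
by a ball. For the Ising model, Pemantle and Peres (\cite{PP}) compared the
recursion with a nonlinear conductance, which Ayuso Ventura and Berger
(\cite{AVB}) estimated on Galton--Watson trees.

\subsection{Locally tree-like graphs}

Let $D$ be a random non-negative integer such that
\begin{equation}\label{hyp:mean}\tag{$H_{\mathrm{mean}}$}
  0<\Et[D^2]<\infty .
\end{equation}
Define $\nu$ by $\Pt(\nu=k)=(k+1)\Pt(D=k+1)/\Et[D]$, and let $m=\Et[\nu]<\infty$.
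From now on, $T$ is a Galton--Watson tree with offspring law $\nu$. The tree
$T^\circ$ has a root with $D$ children, each carrying an independent copy of $T$.
A subscript $k$ denotes truncation at height $k$.

We consider simple graphs $G_n=(V_n,E_n)$ on $n$ vertices such that
\begin{equation}\label{hyp:loc}\tag{$H_{\mathrm{local}}$}
  \begin{gathered}
  2|E_n|/n\to\Et[D],\text{ and for every $k$ the ball of radius $k$}\\
  \text{around a uniform vertex converges in law to $T^\circ_k$.}
  \end{gathered}
\end{equation}
This holds in probability for Erd\H{o}s--R\'enyi graphs, random regular graphs and
uniform graphs with suitably prescribed degrees. By taking subsequences, our limit
theorem then holds in probability.

We use the Lee--Yang theorem in the following form (\cite{Asano,SF,DN}; see also
\cite{LS}).

\begin{fact}\label{fact:LY}
  Let $N\in\{2,3\}$. Replace the field $B$ at each vertex $x$ by a complex number
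  $B_x$ with $\re B_x>0$. Then $Z_G\neq0$.
\end{fact}

Our first result is the Bethe formula.

\begin{theorem}\label{thm:bethe}
  Assume \eqref{hyp:mean} and \eqref{hyp:loc}, and let $\beta,B>0$. Almost surely,
  $f_{T_k}$ converges uniformly to a density $f=f_T$. Let $f_1,f_2,\dots$ be
  independent copies of $f$, independent of $D$, and put
  $F=e^{Bt}\prod_{i=1}^DKf_i$. Then
  \begin{align*}
    \frac1n\log Z_{G_n}&\longrightarrow
    \Phi(\beta,B)=\Et\log\int F-\frac{\Et[D]}2\,\Et\log\int f_1\,Kf_2,\\
    \frac1n\sum_{x\in V_n}\langle\sigma_x\cdot\ee\rangle_{G_n}&\longrightarrow
    M(\beta,B)=\Et[\mathcal M],\qquad\text{where }
    \mathcal M=\frac{\int tF}{\int F}.
  \end{align*}
\end{theorem}

The variable $\mathcal M$ is the magnetization at the root of $T^\circ$. By
convexity of $\log Z_{G_n}$, the function $M$ is non-decreasing in $B$. The
\emph{spontaneous magnetization} is $M_*(\beta)=M(\beta,0+)$. We put
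\[
  \eps=m\rho(\beta)-1 ,
\]
and, when $m>1$, we let $\beta_c$ be the zero of $\eps$.

For the critical behavior we assume that $m>1$ and that
\begin{equation}\label{hyp:kappa}\tag{$H_\kappa$}
  \begin{gathered}
  \text{either $\Et[\nu^3]<\infty$, in which case we set $\kappa=\infty$,}\\
  \text{or $\Pt(\nu>x)\sim c_\nu x^{-\kappa}$ for some $c_\nu>0$ and
  $\kappa\in(1,3]$.}
  \end{gathered}
\end{equation}
Let $W_k$ be the size of generation $k$ of $T$, divided by $m^k$. If
$\Et[\nu^p]<\infty$ with $p>1$, this martingale converges in $L^p$ to a limit $W$
(\cite{BD}). We write $W^\circ=\Et[D]^{-1}\sum_{i\leq D}W(T^\circ[i])$.

Finally, let $m_2=\Et[\nu(\nu-1)]$ and $m_3=\Et[\nu(\nu-1)(\nu-2)]$, and define
\begin{align*}
  \Lambda(y)&=Ay^\kappa, &
  A&=c_\nu\int_0^\infty\frac{1-N\rho'(r)}{r^{\kappa}}\dd r
  &&\text{if $1<\kappa<3$;}\\
  \Lambda(y)&=Ay^3\log\frac1y, &
  A&=\frac{3c_\nu}{N(N+2)} &&\text{if $\kappa=3$.}
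\end{align*}
If $\kappa=\infty$, let $\Lambda(y)=Ay^3$, where, with $\rho_2$ evaluated at
$\beta_c$,
\[
  A=\frac1{N(N+2)}\Big(m_3+\frac{(N+2)\,m_2^2}{m(m-1)}
  -\frac{(N-1)\,m_2^2\,\rho_2}{1-m\rho_2}\Big).
\]
In all cases $A>0$. The next theorem is the main result of the paper.

\begin{theorem}\label{thm:main}
  Under \eqref{hyp:mean}, $M_*(\beta)>0$ if and only if $m\rho(\beta)>1$.

  Assume also that $m>1$ and that \eqref{hyp:kappa} holds. Put
  $\mathsf y=NM(\beta,B)/\Et[D]$. As $(\beta,B)\to(\beta_c,0)$ with
  $\beta\geq\beta_c$ and $B>0$, we have $\mathsf y\to0$,
  \begin{equation}\label{eq:state}
    B+m\eps\,\mathsf y\sim\Lambda(\mathsf y),
  \end{equation}
  and $\mathcal M/\Et[\mathcal M]\to W^\circ$ in $L^1$. In particular, as
  $\beta\downarrow\beta_c$,
  \[
    \frac{N}{\Et[D]}\,M_*(\beta)\sim
    \begin{cases}
      (m\eps/A)^{1/(\kappa-1)} & \text{if $1<\kappa<3$;}\\
      \big(2m\eps/(A\log(1/\eps))\big)^{1/2} & \text{if $\kappa=3$;}\\
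      (m\eps/A)^{1/2} & \text{if $\kappa=\infty$.}
    \end{cases}
  \]
\end{theorem}

At $\beta=\beta_c$, relation \eqref{eq:state} gives the critical isotherm, whose
exponent is $\kappa\wedge3$. For the XY model on Erd\H{o}s--R\'enyi graphs, we can
also work without a field.

\begin{theorem}\label{thm:lro}
  Let $N=2$, $B=0$ and $\beta>0$, and let $G_n$ be the Erd\H{o}s--R\'enyi graph
  with edge probability $c/n$. Put $\bar\sigma=n^{-1}\sum_x\sigma_x$. Then
  $\Et\langle|\bar\sigma|^2\rangle_{G_n}$ tends to $0$ if $c\rho(\beta)\leq1$, and
  has a positive lower limit otherwise. For all but countably many $c$,
  $|\bar\sigma|\to M_*(\beta)$ in probability.
\end{theorem}

The proof of Theorem~\ref{thm:bethe} combines Fact~\ref{fact:LY} with Vitali's
theorem. This is a classical device on lattices (see \cite{FR}), and related
arguments are used for graph limits (\cite{AH}). The main new step is
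Proposition~\ref{prop:trap}, which compares \eqref{eq:cavity} with the conductance
of \cite{PP}. It allows us to run the convex order argument of \cite{Rou} in
Lemma~\ref{lem:convex}.

\begin{remark}
  The exponents agree with those of the Ising model in \cite{DGH}. The term in $A$
  containing $\rho_2$ has no Ising counterpart. It comes from the second spherical
  harmonic of $f$, which has order $\mathsf y^2$ and feeds back into the first.
\end{remark}

\begin{remark}
  We do not treat $N\geq4$, nor degrees of infinite variance. The proof of
  Theorem~\ref{thm:lro} uses Ginibre's inequality, and we have no analogue of it
  for the Heisenberg model.
\end{remark}

\section{Thermodynamic limit}

Averaging over the rotations that fix $\ee$ shows that
\begin{equation}\label{eq:kernel}
  Kf(t)=\int \mathsf k(t,\tau\cdot\ee)f(\tau\cdot\ee)\dd\tau,
\end{equation}
where $\mathsf k(t,t')$ is the mean of
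$\exp\big(\beta tt'+\beta\omega_1\sqrt{(1-t^2)(1-t'^2)}\big)$ over the unit vectors
$\omega$ of $\R^{N-1}$. The function $\mathsf k$ is entire, and
$|\mathsf k(t,t')|\leq e^{2\beta(1+|t'|)}$ for $t\in[-1,1]$. If $f$ is a probability
density, then $e^{-\beta}\leq Kf\leq e^\beta$ on $S$.

We first bound expectations in a complex field, uniformly in the graph.

\begin{lemma}\label{lem:complex}
  Fix $L>0$ and a compact subset of $\{\re B>0\}$. There is a constant $C$ such
  that $|\langle q(\sigma_x\cdot\ee)\rangle_G|\leq C$ on this set, for every finite
  graph $G$, every vertex $x$, and every entire function $q$ with
  $|q(t)|\leq e^{L(1+|t|)}$.
\end{lemma}

\begin{proof}
  Write $t_x=\sigma_x\cdot\ee$. Let $Z(w)$ be the partition function with field $w$
  at $x$ and $B$ elsewhere. It is the Laplace transform of a complex measure on
  $[-1,1]$, and its zeros $w_j$ satisfy $\re w_j\leq0$.

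  Let $Q$ be $e^wZ(w)$ divided by finitely many of the factors $w-w_j$. Then $Q$ is
  entire of exponential type and has no zero in the right half-plane. Its indicator
  is at most $0$ in the direction of the negative axis, hence at least $0$ in the
  opposite direction. Any function with these properties satisfies
  $|Q(w)|\geq|Q(-\bar w)|$ for $\re w>0$ (\cite[Theorem~7.8.1]{Boas}). Applying this
  to $Q(a+\cdot)$ for all $a>0$ gives $\re(Q'/Q)\geq0$ in the right half-plane. At
  $w=B$, we obtain
  \[
    1+\re\langle t_x\rangle_G\geq\sum_j\re\frac1{B-w_j}
    \geq\re B\sum_j\frac1{|B-w_j|^2}.
  \]
  The analytic function $B\mapsto1+\langle t_x\rangle_G$ thus has a non-negative
  real part, and its value at $B=1$ lies in $[0,2]$. It is therefore bounded on
  compact sets, uniformly in $(G,x)$. So is the last sum.

  Hadamard's factorization and the bound $|(1-u)e^u|\leq e^{|u|^2/2}$ now give
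  \[
    |\langle e^{st_x}\rangle_G|=|Z(B+s)/Z(B)|\leq e^{C(|s|+|s|^2)},\qquad
    s\in\mathbb C.
  \]
  By Cauchy's estimates, $|\langle t_x^j\rangle_G|\leq(C'\sqrt j)^j$, while the
  $j$-th Taylor coefficient of $q$ has modulus at most $e^L(eL/j)^j$. It remains to
  sum over $j$.
\end{proof}

\begin{lemma}\label{lem:local}
  Almost every realization of $T$ has the following property, and so does almost
  every realization of $T^\circ$. Let $(H_k,\rt)$ be finite rooted graphs such that
  the ball of radius $k$ in $H_k$ agrees with that of the tree. Then, for every
  $B>0$, the law of $\sigma_\rt$ in $H_k$ converges weakly, and the limit does not
  depend on $(H_k)$.
\end{lemma}

\begin{proof}
  We begin with large $B$. Let $\|\cdot\|$ be the Lipschitz seminorm on $S$ for the
  Euclidean distance. Let $V(j,B)$ be the supremum of the trace of the covariance of
  $\sigma$, over all densities proportional to $e^{Bt+w(\sigma)}$ with
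  $|w|\leq\beta(j+1)$. Then $V\leq1$, and $V(j,B)\to0$ as $B\to\infty$.

  Fix two configurations of spins at height $k$. They induce two densities $f,g$ at
  the root of the subtree of a vertex with $j$ children. For $|b|\leq\beta$,
  \[
    \nabla_b\log\frac{\int e^{b\cdot\sigma}f}{\int e^{b\cdot\sigma}g}
    =\int_0^1\operatorname{Cov}_s\big(\sigma,\log(f/g)\big)\dd s,
  \]
  where $\operatorname{Cov}_s$ refers to the density proportional to
  $e^{b\cdot\sigma}f^sg^{1-s}$. Writing the covariance with two independent copies
  of $\sigma$ gives
  \[
    \|\log(Kf/Kg)\|\leq\beta V(j,B)\,\|\log(f/g)\| .
  \]
  Write $|x|$ for the height of $x$ and $\nu_x$ for its number of children. By
  iteration, the two densities at the root satisfy
  \[
    \|\log(f/g)\|\leq2\beta\sum_{|x|=k}\ \prod_{\rt\prec x'\prec x}
    \beta V(\nu_{x'},B),
  \]
  the product being over the ancestors of $x$ other than $\rt$ and $x$. The right
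  side has mean $2\beta\,\Et[\nu_\rt]\,(\beta\,\Et[\nu V(\nu,B)])^{k-1}$. By
  dominated convergence, this is summable in $k$ for all large $B$.

  The law of $\sigma_\rt$ in $H_{k'}$, $k'\geq k$, is a mixture of such densities.
  Hence, almost surely, the conclusion holds for all large rational $B$. By
  Lemma~\ref{lem:complex} and Vitali's theorem, each moment
  $\langle(\sigma_\rt\cdot\ee)^j\rangle_{H_k}$ then converges on $\{\re B>0\}$ to a
  limit that does not depend on $(H_k)$. For $B>0$ these moments determine the law
  of $\sigma_\rt$, which is invariant under the isometries fixing $\ee$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bethe}]
  By Lemma~\ref{lem:local} and \eqref{eq:kernel}, $Kf_{T_k}$ converges locally
  uniformly in $t\in\mathbb C$. By \eqref{eq:cavity}, so does $f_{T_k}$, and the
  limits satisfy \eqref{eq:cavity}.

  Let $\delta_k$ be the oscillation of $\langle\sigma_\rt\cdot\ee\rangle_H$ over all
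  finite rooted graphs $H$ whose ball of radius $k$ is $T_k^\circ$. The lemma shows
  that $\delta_k\to0$ almost surely. By \eqref{hyp:loc}, the average magnetization
  of $G_n$ is within $\Et[\delta_k]+o(1)$ of $M(\beta,B)$. This proves the second
  limit.

  Next we check that $\partial_B\Phi=M$. By Lemma~\ref{lem:complex} and
  \eqref{eq:kernel}, $Kf(t)$ extends analytically in $B$, with deterministic local
  bounds that are uniform in $t\in[-1,1]$. We may therefore differentiate under the
  expectations. Since $K$ is symmetric,
  \[
    \partial_B\Phi=M+\Et\sum_{i=1}^D
    \frac{\int (F/Kf_i)\,\partial_BKf_i}{\int (F/Kf_i)\,Kf_i}
    -\Et[D]\,\Et\frac{\int f_1\,\partial_BKf_2}{\int f_1\,Kf_2}.
  \]
  The last two terms cancel, by the definition of $\nu$ and by \eqref{eq:cavity}.

  Put $P_n(B)=n^{-1}\log Z_{G_n}$. We have shown that
  $P_n(B')-P_n(B)\to\Phi(\beta,B')-\Phi(\beta,B)$. Jensen's inequality gives
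  \[
    \beta\rho(B')^2|E_n|/n\leq P_n(B')-\log\zeta(B')\leq\beta|E_n|/n .
  \]
  As $B'\to\infty$, the density $f$ concentrates at $\ee$, so that
  $\Phi(\beta,B')-\log\zeta(B')\to\beta\,\Et[D]/2$ by dominated convergence. Letting
  $n\to\infty$ and then $B'\to\infty$ proves the first limit.
\end{proof}

\section{Algebraic identities and critical temperature}

Let $\LL$ be the set of entire functions that are positive on $[-1,1]$ and are
locally uniform limits of polynomials
\begin{equation}\label{eq:product}
  c\prod_i(1+a_it),\qquad c>0,\quad a_i\in[0,1).
\end{equation}
It contains $e^{Bt}$ and is stable under products. The next lemma is of Lee--Yang
type, and its proof is in the appendix.

\begin{lemma}\label{lem:zeros}
  If $f\in\LL$, then $Kf\in\LL$.
\end{lemma}

Hence $f_{T_k}$, $f_T$ and $F$ belong to $\LL$. We measure a function $f\in\LL$ in
three ways:
\[
  h(f)=\frac{f'(0)}{f(0)},\qquad
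  \eta(f)=\frac12\log\frac{f(1)}{f(-1)},\qquad
  \mu(f)=N\,\frac{\int tf}{\int f}.
\]
The first two are additive under products. For \eqref{eq:product} they equal
$\sum a_i$ and $\sum\artanh a_i$, so $0\leq h\leq\eta$. The third behaves well
under $K$: since $K$ is symmetric, $K1=\zeta(\beta)$ and
$Kt=\zeta(\beta)\rho t$,
\begin{equation}\label{eq:mu}
  \mu(Kf)=\rho\,\mu(f).
\end{equation}
Expanding the product \eqref{eq:product} also gives
\begin{equation}\label{eq:coeff}
  0\leq f^{(j+1)}(0)\leq h(f)\,f^{(j)}(0),\qquad j\geq0 .
\end{equation}

Write $\zeta(r)=\Gamma(r^2)$ with $\Gamma$ entire. Then
$Ke^{at}=\Gamma(\beta^2+2\beta at+a^2)$, and
$(2\beta)^j\Gamma^{(j)}(\beta^2)=\zeta(\beta)\rho_j$. Comparing powers of $a$, we
get the following identity for polynomials, and hence on $\LL$:
\begin{equation}\label{eq:taylor}
  (Kf)^{(l)}(0)=\zeta(\beta)\sum_{j\geq0}
  \frac{\rho_{l+j}}{j!\,(2\beta)^j}\,f^{(l+2j)}(0).
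\end{equation}
We need two classical properties of Bessel functions.

\begin{fact}\label{fact:bessel}
  For all $j\geq0$, $\rho_{j+1}\leq\rho\,\rho_j$. Moreover, $\rho''(r)<0$ for
  $r>0$.
\end{fact}

The first follows from the monotonicity of $I_{a+1}/I_a$ in $a$ (\cite{Amos}). The
second is checked in the appendix. Together they show that $A>0$, because
$\rho_2\leq m^{-2}$ at $\beta_c$.

We can now compare one step of the recursion with the concave function
\[
  \phi(x)=\frac{x}{\sqrt{1+x^2}} .
\]

\begin{lemma}\label{lem:step}
  Let $f\in\LL$, $h=h(f)$ and $\eta=\eta(f)$. Then
  \begin{gather}
    \phi(h)\leq\mu(f)\leq h,\label{eq:step1}\\
    \rho\,\phi(h)\leq h(Kf)\leq\beta\wedge\rho h,\label{eq:step2}\\
    \eta(Kf)\leq\rho\,a\,\phi(\eta/a),\label{eq:step3}
  \end{gather}
  where $a\geq1$ can be chosen uniformly for $\beta$ in a compact subset of
  $(0,\infty)$.
\end{lemma}

\begin{proof}
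  We may assume that $f$ has the form \eqref{eq:product}. Let $f_e$ and $f_o$ be its
  even and odd parts. For $t\in[0,1]$ we have
  $f_o/f_e=\tanh\sum_i\artanh(a_it)$, so
  \begin{equation}\label{eq:oddeven}
    \tanh(ht)\leq f_o(t)/f_e(t)\leq\tanh(\eta t).
  \end{equation}
  Let $\pi$ be a symmetric probability on $[-1,1]$. Both $f_e$ and $t\tanh(ht)$
  increase with $|t|$, and $\tanh(ht)\geq\phi(ht)\geq t\phi(h)$ on $[0,1]$.
  Chebyshev's correlation inequality therefore gives
  \begin{equation}\label{eq:cheb}
    \frac{\int tf\dd\pi}{\int f\dd\pi}
    \geq\frac{\int t\tanh(ht)f_e\dd\pi}{\int f_e\dd\pi}
    \geq\phi(h)\int t^2\dd\pi .
  \end{equation}
  Taking for $\pi$ the law of $t$ under $\dd\sigma$ yields $\mu(f)\geq\phi(h)$. The
  bound $\mu(f)\leq h$ follows term by term from \eqref{eq:coeff} and
  $N\int t^{2j+2}\leq(2j+1)\int t^{2j}$.

  Now fix a unit vector $\ee'\perp\ee$, and let $\pi$ be the law of $t$ under the
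  density proportional to $e^{\beta\sigma\cdot\ee'}$. Differentiating $Kf$ at $\ee'$
  in the direction $\ee$ gives
  \[
    h(Kf)=\beta\,\frac{\int tf\dd\pi}{\int f\dd\pi}\leq\beta .
  \]
  For $f=1+t$ this identity reads $\beta\int t^2\dd\pi=\rho$. So \eqref{eq:cheb}
  gives $h(Kf)\geq\rho\phi(h)$. The bound $h(Kf)\leq\rho h$ follows term by term
  from \eqref{eq:taylor}, \eqref{eq:coeff} and Fact~\ref{fact:bessel}.

  We turn to \eqref{eq:step3}. By \eqref{eq:coeff} and \eqref{eq:oddeven},
  $f_e'\leq hf_o\leq\eta\tanh(\eta t)f_e$ on $[0,1]$. Thus $f_e/\cosh(\eta t)$ is
  non-increasing in $|t|$, whereas $\tanh(\beta t)\tanh(\eta t)$ is non-decreasing.
  By \eqref{eq:oddeven} and Chebyshev's inequality,
  \[
    \tanh\eta(Kf)=\frac{\int\sinh(\beta t)f_o}{\int\cosh(\beta t)f_e}
    \leq\frac{\int\sinh(\beta t)\tanh(\eta t)f_e}{\int\cosh(\beta t)f_e}
    \leq\frac{\int\sinh(\beta t)\sinh(\eta t)}{\int\cosh(\beta t)\cosh(\eta t)} .
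  \]
  This means that $\eta(Kf)\leq\chi(\eta)$, where
  $\chi(x)=\frac12\log\big(\zeta(\beta+x)/\zeta(\beta-x)\big)$.

  The function $\rho$ is odd and strictly concave on $(0,\infty)$. Hence
  $\chi'(x)=\frac12(\rho(\beta+x)+\rho(\beta-x))$ lies in $(0,\rho)$ for $x>0$, and
  $\rho^2\chi(x)^{-2}-x^{-2}$ is positive. It extends continuously to
  $(\beta,x)\in(0,\infty)\times[0,\infty]$, with the positive values
  $-\rho''(\beta)/(3\rho)$ at $x=0$ and $\rho^2/\beta^2$ at $x=\infty$. It is
  therefore bounded below by some $a^{-2}\leq1$, locally uniformly in $\beta$. This
  is the inequality $\chi(x)\leq\rho a\phi(x/a)$.
\end{proof}

Define $X_0=B$ and
\begin{equation}\label{eq:X}
  X_{k+1}(T)=B+\rho\sum_{i=1}^\nu\phi\big(X_k(T[i])\big).
\end{equation}
Apart from the source $B$, this is the recursion for the $L^3$ capacity in
\cite[Lemma~3.1]{PP}. The sequence $(X_k)$ increases to a limit $X\leq B+\nu$.

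\begin{proposition}\label{prop:trap}
  Almost surely, $X\leq h(f_T)\leq aX$.
\end{proposition}

\begin{proof}
  We claim that $X_k\leq h(f_{T_k})\leq\eta(f_{T_k})\leq aX_k$. For $k=0$, both
  middle terms equal $B$. The induction step follows from \eqref{eq:cavity}, the
  additivity of $h$ and $\eta$, \eqref{eq:step2}, \eqref{eq:step3} and the
  monotonicity of $\phi$. Now let $k\to\infty$.
\end{proof}

We come to the convex order. Write $\widehat\xi=\xi/\Et[\xi]$. Write
$\xi\preceq\xi'$ if $\Et\Psi(\xi)\leq\Et\Psi(\xi')$ for every continuous convex
$\Psi:\R_+\to\R_+$.

\begin{fact}\label{fact:lorenz}
  If $\xi\geq0$ and $0<\Et[\xi]<\infty$, then
  $\widehat{\phi(\xi)}\preceq\widehat\xi$.
\end{fact}

With $x/(1+x)$ in place of $\phi$, this is the inequality used in
\cite{HuShi,Hu,Rou}. The general principle goes back at least to \cite{MOP}, and we
recall the proof in the appendix. The next lemma adapts the central lemma of
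\cite{Rou} to \eqref{eq:X}.

\begin{lemma}\label{lem:convex}
  Assume that $m>1$ and $\Et[\nu^p]<\infty$ for some $p>1$. Then
  $\widehat X\preceq W$ for all $\beta,B>0$. In particular, the variables
  $\widehat X^p$ are uniformly integrable over all $\beta,B>0$.
\end{lemma}

\begin{proof}
  We show by induction that $\widehat X_k\preceq W_k$. Both sides equal $1$ for
  $k=0$. Dividing \eqref{eq:X} by its mean gives, for some $\theta\in(0,1)$,
  \[
    \widehat X_{k+1}=1-\theta+\theta Y,\qquad
    Y=\frac1m\sum_{i=1}^\nu\frac{\phi(X_k(T[i]))}{\Et\,\phi(X_k)} .
  \]
  Since $\Et[Y]=1$, convexity and Jensen's inequality give
  $\widehat X_{k+1}\preceq Y$. Condition on $\nu$ and replace the independent
  summands of $Y$ one at a time. By Fact~\ref{fact:lorenz} and the induction
  hypothesis,
  \[
    Y\preceq\frac1m\sum_{i=1}^\nu W_k(T[i])=W_{k+1}.
  \]
  As $W_k$ is a conditional expectation of $W$, we have $W_k\preceq W$. Fatou's
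  lemma gives $\widehat X\preceq W$. For the last assertion, take
  $\Psi(x)=(x-r)_+^p$ and let $r\to\infty$.
\end{proof}

Let $u=\Et[X]$. Taking expectations in \eqref{eq:X} gives
$B+\eps u=m\rho\,\Et[X-\phi(X)]$. The function $x-\phi(x)$ lies between two positive
multiples of the convex function $\Theta(x)=x^3/(1+x)^2$. So, for absolute constants
$c,C>0$,
\begin{equation}\label{eq:scalar}
  c\,m\rho\,\Theta(u)\leq B+\eps u\leq C\,m\rho\,\Et\,\Theta(uW).
\end{equation}
The lower bound is Jensen's inequality. The upper bound holds under the hypotheses
of Lemma~\ref{lem:convex}. By dominated convergence, $\Et\,\Theta(uW)=o(u)$ as
$u\to0$.

From now on, $f=f_T$, $h=h(f)$ and
\[
  y=\Et[h(Kf)].
\]
By \eqref{eq:cavity} and Proposition~\ref{prop:trap},
\begin{equation}\label{eq:uy}
  u\leq\Et[h]=B+my\leq au .
\end{equation}

\begin{proof}[Proof of the first assertion of Theorem~\ref{thm:main}]
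  We have $N\mathcal M=\mu(F)$ and $h(F)=B+\sum_{i\leq D}h(Kf_i)$. By
  \eqref{eq:step1} and \eqref{eq:step2},
  \[
    \frac{\Pt(D\geq1)}{\sqrt{1+\beta^2}}\,y\leq NM\leq B+\Et[D]\,y
    \leq B+\Et[D]\,au .
  \]
  If $\eps\leq0$, then $u\to0$ as $B\to0$, by the lower bound in \eqref{eq:scalar}
  (or because $u=B$, if $m=0$). Thus $M_*(\beta)=0$.

  Let $\eps>0$. If $\nu$ is bounded, the upper bound in \eqref{eq:scalar} shows that
  $u$ stays away from $0$ as $B\to0$. In general, keep only the first $k$ children of
  each vertex, with $k$ so large that $\rho\,\Et[\nu\wedge k]>1$. This decreases $X$,
  so $u$ again stays away from $0$. By \eqref{eq:uy}, so does $y$, and
  $M_*(\beta)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lro}]
  Here $D$ and $\nu$ are Poisson with mean $c$. We write $M_*^c$ for $M_*(\beta)$,
  and set
  \[
    p_n(c,B)=\tfrac1n\Et\log Z_{G_n},\quad
    \ell_n(c,B)=\Et\log\langle e^{\beta\sigma_1\cdot\sigma_2}\rangle_{G_n},\quad
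    q_n(c,B)=\Et\langle\sigma_1\cdot\sigma_2\rangle_{G_n}.
  \]
  By exchangeability, $q_n=\Et\langle|\bar\sigma|^2\rangle_{G_n}+O(1/n)$.
  Differentiating in the edge probability gives
  $\partial_cp_n=\ell_n/2+O(1/n)$, locally uniformly in $c$.

  Let $\vartheta$ be the angle between $\sigma_1$ and $\sigma_2$. By Ginibre's
  inequality (\cite{Ginibre}), $\langle\cos j\vartheta\rangle$ and
  $\langle\sigma_1\cdot\ee\rangle$ are non-decreasing in $B$ and in the edge set. In
  particular, $q_n$ and $M_*^c$ are non-decreasing in $c$. Since
  $e^{\beta\cos\vartheta}=I_0(\beta)+2\sum_{j\geq1}I_j(\beta)\cos j\vartheta$, we
  also have
  \[
    \ell_n(c,B)-\ell_n(c,0)\geq2I_1(\beta)e^{-\beta}
    \big(q_n(c,B)-q_n(c,0)\big)\geq0 .
  \]
  As $0\leq p_n(c,B)-p_n(c,0)\leq B$, integration gives, for $0<\delta<c$,
  \[
    \delta\,q_n(c,0)\geq\int_{c-\delta}^cq_n(s,0)\dd s
    \geq\int_{c-\delta}^cq_n(s,B)\dd s-C(B+1/n).
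  \]
  For $B>0$, Theorem~\ref{thm:bethe} and Jensen's inequality give
  $\liminf q_n(s,B)\geq(M_*^s)^2$. Letting $n\to\infty$, $B\to0$ and $\delta\to0$ in
  this order, we obtain
  \[
    \liminf_{n\to\infty}q_n(c,0)\geq(M_*^{c-})^2 .
  \]

  Conversely, at zero field and for any $v\in S$, the Gibbs probability of
  $\{\bar\sigma\cdot v>M_*^c+\delta\}$ is at most
  $\exp\big(n(P_n(B)-P_n(0)-B(M_*^c+\delta))\big)$. For small $B$ this tends to $0$
  in probability, by Theorem~\ref{thm:bethe}. Using finitely many directions $v$, we
  find that $|\bar\sigma|\leq M_*^c+2\delta$ with probability tending to $1$.

  The two bounds and the first assertion of Theorem~\ref{thm:main} give the
  threshold. They also give the convergence of $|\bar\sigma|$ at every continuity
  point of the monotone function $c\mapsto M_*^c$.
\end{proof}

\section{Convergence in $L^1$ and equation of state}

In this section, we assume $m>1$ and \eqref{hyp:kappa}. All limits are taken as
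$(\beta,B)\to(\beta_c,0)$ with $\beta\geq\beta_c$ and $B>0$, and all constants are
uniform near this point.

Since $u\leq B+m$, the lower bound in \eqref{eq:scalar} gives $u\to0$. The upper
bound then gives $B=o(u)$. Combining this with \eqref{eq:uy},
Proposition~\ref{prop:trap} and Lemma~\ref{lem:convex}, we obtain
\begin{equation}\label{eq:apriori}
  \begin{gathered}
  y\to0,\qquad B=o(y),\qquad\Et[h]\sim my,\\
  (h/y)^p\text{ is uniformly integrable whenever $p\geq1$ and $\Et[\nu^p]<\infty$.}
  \end{gathered}
\end{equation}

\begin{proof}[Proof of the $L^1$ convergence in Theorem~\ref{thm:main}]
  Iterating the bound $h(Kf)\leq\rho h(f)$ gives, for fixed $k$,
  \[
    h\leq B\sum_{j<k}(m\rho)^jW_j+\rho^k\sum_{|x|=k}h(f_{T[x]}).
  \]
  The right side has mean $(1+o(1))\Et[h]$. Hence
  $\widehat h-m^{-k}\sum_{|x|=k}\widehat h(T[x])\to0$ in $L^1$.

  Fix $p\in(1,2]$ with $p<\kappa$. For independent centered variables,
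  $\Et|\sum\xi_i|^p\leq2\sum\Et|\xi_i|^p$ (\cite{vBE}). Conditioning on $T_k$ and
  using \eqref{eq:apriori}, we get
  \[
    \Et\Big|m^{-k}\sum_{|x|=k}\widehat h(T[x])-W_k\Big|^p\leq Cm^{-k(p-1)} .
  \]
  Letting $k\to\infty$ shows that $\widehat h\to W$ in $L^1$.

  The non-negative variable $\rho h-h(Kf)$ has mean $o(y)$, so $h(Kf)/y\to W$ in
  $L^1$. It follows that $h(F)/y\to\Et[D]W^\circ$ in $L^1$. By \eqref{eq:step1},
  $\mu(F)/y$ has the same limit. This proves the claim, and also that
  $\mathsf y\sim y$.
\end{proof}

We now write \eqref{eq:cavity} as $f\propto e^{Bt}\prod_{i\leq\nu}g_i$. The $g_i$
are independent copies of $Kf$, independent of $\nu$. Put $h_i=h(g_i)\leq\beta$, so
that $h=B+\sum_ih_i$ and $\Et[h_1]=y$. For $g\in\LL$, let
\[
  d(g)=h(g)-\mu(g),
\]
which lies between $0$ and $h(g)\wedge h(g)^3$ by \eqref{eq:step1}. The loss at the
root is
\[
  \Delta=B+\sum_i\mu(g_i)-\mu(f)=d(f)-\sum_id(g_i).
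\]
By \eqref{eq:mu}, $\Et[\Delta]=B+\eps\,\Et[\mu(f)]$. By \eqref{eq:apriori},
$\Et[\mu(f)]\sim my$. Since $\eps\geq0$ and $\mathsf y\sim y$, the equation of
state \eqref{eq:state} reduces to
\begin{equation}\label{eq:goal}
  \Et[\Delta]\sim\Lambda(y).
\end{equation}
The asymptotics of $M_*$ follow from \eqref{eq:state} by letting $B\to0$ first,
which is allowed because $M_*(\beta)>0$ for $\beta>\beta_c$.

\begin{proof}[End of the proof of Theorem~\ref{thm:main} in the case $\kappa=\infty$]
  For $g\in\LL$, let $\gamma_j(g)=g^{(j)}(0)/g(0)$, which lies in $[0,h(g)^j]$. Since
  $\int t^2=1/N$ and $\int t^4=3/(N(N+2))$,
  \[
    d(g)=\frac{h(g)\gamma_2(g)}{2N}-\frac{\gamma_3(g)}{2(N+2)}
    +O\big(h(g)^3\wedge h(g)^5\big).
  \]
  The derivatives $\lambda_j(g)=(\log g)^{(j)}(0)$ are additive under products, and
  vanish on $e^{Bt}$ for $j\geq2$. As functionals on $\LL$, they satisfy
  $\gamma_2=\lambda_2+h^2$ and $\gamma_3=\lambda_3+3h\lambda_2+h^3$. The terms in
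  $\lambda_3$ therefore cancel in $\Delta$, and
  \[
    N(N+2)\Delta=h^3-\sum_ih_i^3
    +(N-1)\sum_i(h-h_i)\big(h_i^2-\gamma_2(g_i)\big)+O(h^3\wedge h^5).
  \]
  By \eqref{eq:apriori} with $p=3$, the remainder has mean $o(y^3)$. Independence and
  $B=o(y)$ then give
  \begin{equation}\label{eq:cubic}
    N(N+2)\,\Et[\Delta]=m_3y^3+(N+2)m_2y\,\Et[h_1^2]
    -(N-1)m_2y\,\Et[\gamma_2(g_1)]+o(y^3).
  \end{equation}

  It remains to compute two means. By \eqref{eq:step2} and \eqref{eq:taylor},
  \[
    h(Kf)^2=\rho^2h^2+O(h^2\wedge h^4),\qquad
    \gamma_2(Kf)=\rho_2\gamma_2(f)+O(h^2\wedge h^4).
  \]
  These errors have mean $o(y^2)$, by \eqref{eq:apriori}. The additivity of
  $\lambda_2$ gives $\gamma_2(f)-\sum_i\gamma_2(g_i)=h^2-\sum_ih_i^2$, and this
  variable has mean $m_2y^2+o(y^2)$. Hence
  \begin{align*}
    \Et[h_1^2]&=\rho^2\big(m\,\Et[h_1^2]+m_2y^2\big)+o(y^2),\\
    \Et[\gamma_2(g_1)]&=\rho_2\big(m\,\Et[\gamma_2(g_1)]+m_2y^2\big)+o(y^2).
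  \end{align*}
  Since $m\rho_2\leq m\rho^2\to1/m<1$, we obtain
  \[
    \Et[h_1^2]\sim\frac{m_2\,y^2}{m(m-1)},\qquad
    \Et[\gamma_2(g_1)]\sim\frac{m_2\,\rho_2\,y^2}{1-m\rho_2}.
  \]
  Inserting these in \eqref{eq:cubic} proves \eqref{eq:goal}.
\end{proof}

When $\kappa\leq3$, the loss comes from vertices with many children. At such a
vertex $f$ is close to a multiple of $e^{ht}$, for which $d$ equals
\[
  \psi(h)=h-N\rho(h).
\]
The function $\psi(x)$ is comparable to $x\wedge x^3$, and
$|\psi''(x)|\leq C(1\wedge x)$. We need two deterministic estimates.

\begin{lemma}\label{lem:errors}
  We have
  \begin{gather}
    |\Delta|\leq C\Big(h^3-\sum_ih_i^3\Big),\label{eq:err1}\\
    |d(f)-\psi(h)|\leq C(1\wedge h)\sum_ih_i^2 .\label{eq:err2}
  \end{gather}
\end{lemma}

\begin{proof}
  Let $g,\tilde g\in\LL$ have integral $1$, and put $x=h(g)$ and
  $\tilde x=h(\tilde g)$. We claim that
  \begin{equation}\label{eq:two}
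    |\mu(g\tilde g)-\mu(g)-\mu(\tilde g)|\leq Cx\tilde x(x+\tilde x).
  \end{equation}
  If $x\leq1$, then \eqref{eq:coeff} shows that $g$ has odd part $O(x)$ and even part
  $1+O(x^2)$. So if $x,\tilde x\leq1$,
  \[
    \int g\tilde g=1+O(x\tilde x),\qquad
    N\int tg\tilde g=\mu(g)+\mu(\tilde g)+O\big(x\tilde x(x+\tilde x)\big),
  \]
  which gives \eqref{eq:two}. If $x\leq1<\tilde x$, then $g=1+O(x)$ and
  $|\mu|\leq N$, so the left side of \eqref{eq:two} is $O(x)$. If $x,\tilde x>1$,
  the claim is trivial.

  Now multiply $e^{Bt}$ by the $g_i$ one at a time. The errors telescope, because
  $3x\tilde x(x+\tilde x)=(x+\tilde x)^3-x^3-\tilde x^3$. Together with
  $|B-\mu(e^{Bt})|\leq B^3$, this proves \eqref{eq:err1}.

  For \eqref{eq:err2}, write $g_i=g_i(0)e^{h_it+w_i(t)}$ on $[-1,1]$. The even part
  of $w_i$ is $O(h_i^2)$ and its odd part is $O(h_i^3)$. Indeed, this follows from
  \eqref{eq:product} if $h_i\leq1/2$, and from $|w_i|\leq3\beta$ otherwise. Thus
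  $f\propto e^{ht+w}$ with $w=\sum_iw_i$, and we must bound
  $|\mu(f)-\mu(e^{ht})|$.

  Multiplying a positive function by $e^w$ changes $\mu$ by at most $C\sup|w|$. This
  settles the case $h>1$. If $h\leq1$, removing the odd part of $w$ costs at most
  $C\sum_ih_i^3\leq Ch\sum_ih_i^2$. Removing the even part then multiplies
  $\mu=N\int t\sinh(ht)e^w/\int\cosh(ht)e^w$ by $1+O(\sum_ih_i^2)$, and this ratio is
  $O(h)$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main} in the case $\kappa\leq3$]
  Let $\bar h=\Et[h\mid\nu]=B+\nu y$. We have
  $\Et\,\psi(\nu y)=\int_0^\infty\psi'(r)\Pt(\nu>r/y)\dd r$, where $\psi'$ is bounded
  and $\psi'(r)\sim3r^2/(N(N+2))$ at $0$. With \eqref{hyp:kappa} and $B=o(y)$, this
  gives
  \begin{equation}\label{eq:main}
    \Et\,\psi(\bar h)\sim\Et\,\psi(\nu y)\sim\Lambda(y),\qquad y^3=o(\Lambda(y)).
  \end{equation}

  If $\kappa<3$, choose $p$ with $(\kappa+1)/2<p<\kappa\wedge2$. If $\kappa=3$, let
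  $p=2$. In both cases $y^{2p-1}=o(\Lambda(y))$. By \eqref{eq:step2} and
  \eqref{eq:apriori}, $\Et[h_1^2]\leq\beta^{2-p}\Et[h^p]\leq Cy^p$. Since
  $1\wedge\bar h\leq(2\nu y)^{p-1}$ when $\nu\geq1$,
  \begin{equation}\label{eq:R}
    R:=\Et[\nu(1\wedge\bar h)]\,\Et[h_1^2]\leq Cy^{2p-1}=o(\Lambda(y)).
  \end{equation}

  Next we bound $\Et[h_1^3]$. Expanding the cube gives
  \begin{equation}\label{eq:cube}
    \Et\Big[h^3-\sum_ih_i^3\Bigm|\nu\Big]\leq\bar h^3+3\nu\bar h\,\Et[h_1^2].
  \end{equation}
  By \eqref{eq:step2},
  $h(Kf)^3\leq\rho^3\sum_ih_i^3+\beta^3\wedge(h^3-\sum_ih_i^3)$. Taking expectations,
  \begin{equation}\label{eq:third}
    (1-m\rho^3)\,\Et[h_1^3]\leq C\big(\Et[1\wed\bar h^3]+R\big)\leq C\Lambda(y),
  \end{equation}
  where $m\rho^3\to m^{-2}<1$.

  Now fix $k$. By \eqref{eq:err1} and \eqref{eq:cube}, the event $\{\nu\leq k\}$
  contributes $O(y^3+y^{p+1})=o(\Lambda(y))$ to $\Et[\Delta]$. It contributes
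  $O(y^3)$ to $\Et\,\psi(\bar h)$.

  On $\{\nu>k\}$ we compare $\Delta$ with $\psi(\bar h)$ in three steps. Put
  \[
    r_\nu=\nu\,\Et[h_1^3]+\nu(1\wedge\bar h)\,\Et[h_1^2].
  \]
  First, $0\leq\Et[\sum_id(g_i)\mid\nu]\leq r_\nu$. Second, \eqref{eq:err2} and
  $1\wedge h\leq h_i+1\wedge(h-h_i)$ give
  $\Et[\,|d(f)-\psi(h)|\mid\nu]\leq Cr_\nu$. Third, by Taylor's formula,
  \[
    \big|\Et[\psi(h)\mid\nu]-\psi(\bar h)\big|
    \leq C\,\Et\big[(h-\bar h)^2\big(1\wedge(h+\bar h)\big)\bigm|\nu\big]
    \leq Cr_\nu .
  \]
  For the last inequality, use the bound $1$ when $\bar h\geq1$. When $\bar h<1$,
  write $h+\bar h=(h-\bar h)+2\bar h$ and use the additivity of the second and third
  central moments.

  Summing these estimates and applying \eqref{eq:R} and \eqref{eq:third}, we find
  \[
    \big|\Et[\Delta]-\Et\,\psi(\bar h)\big|
    \leq C\,\Et[\nu\mathbf 1_{\nu>k}]\,\Lambda(y)+o(\Lambda(y)),
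  \]
  with $C$ independent of $k$. Let $k\to\infty$. By \eqref{eq:main}, this proves
  \eqref{eq:goal}.
\end{proof}

\section*{Appendix: deferred proofs}

\begin{proof}[Proof of Lemma~\ref{lem:zeros}]
  By \eqref{eq:kernel}, it suffices to treat a polynomial $f$ of the form
  \eqref{eq:product}, with $l$ factors. By \eqref{eq:taylor}, $Kf$ is a polynomial
  with non-negative coefficients, and it is positive on $[-1,1]$. So we only have to
  show that its zeros are real.

  Let $K_n$ be the operator with kernel $(1+\alpha\,\sigma\cdot\tau)^n$, where
  $\alpha=\beta/n<1$. By rotation invariance, $K_nf$ is a polynomial of degree at
  most $l\wedge n$, and it converges to $Kf$. By Hurwitz's theorem, it is enough to
  show that $K_nf$ has real zeros.

  \emph{The case $N=2$.} Put $t=(z+z^{-1})/2$. The functions $z^{n+l}f(t)$ and
  $z^{n+l}(1+\alpha t)^n$ are polynomials in $z$ with zeros in $(-\infty,0]$. Their
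  coefficientwise product is $z^{n+l}K_nf(t)$. By Mal\'o's theorem (see \cite{RS}),
  the coefficientwise product of two such polynomials has only real zeros.

  \emph{The case $N=3$.} Call a polynomial \emph{stable} if it does not vanish when
  all its variables have positive real part. Let $z$ and $w$ be stereographic
  coordinates of $\sigma$ and $\tau$, so that
  \[
    t=\frac{1-|z|^2}{1+|z|^2},\qquad
    1+\sigma\cdot\tau=\frac{2\,|1+z\bar w|^2}{(1+|z|^2)(1+|w|^2)} .
  \]
  Put $s=n+l$. Then
  \[
    (1+|z|^2)^nK_nf(t)=c\int\frac{P(z,\bar z,w,\bar w)}{(1+|w|^2)^{s}}\dd\tau,
  \]
  where $P(z,z',w,w')=Q^n\prod_i\big(1+a_i+(1-a_i)ww'\big)$ and
  \[
    Q=(1-\alpha)(1+zz')(1+ww')+2\alpha(1+zw')(1+z'w).
  \]

  We check that $Q$ is stable. If $\re z'>0$ and $\re w'>0$, the map
  $U(x)=(1+xw')/(1+xz')$ sends the right half-plane to a disc or a point, which does
  not contain $0$. So $U(z)/U(w)$ is never a negative number, and $Q\neq0$. Hence $P$
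  is stable.

  Since $|w|^2/(1+|w|^2)$ is uniform on $[0,1]$,
  \[
    (s+1)\int\frac{w^j\bar w^{j'}}{(1+|w|^2)^s}\dd\tau
    =\mathbf 1_{j=j'}\binom sj^{-1},\qquad 0\leq j,j'\leq s .
  \]
  This linear form is the composition of the following three operations.
  \begin{enumerate}
    \item Replace $w^j$ by the $j$-th elementary symmetric polynomial in
      $w_1,\dots,w_s$, divided by $\binom sj$, and do the same for $w'$. This
      preserves stability, by the Grace--Walsh--Szeg\H{o} theorem (\cite{RS}).
    \item Apply $\prod_{i\leq s}(1+\partial_{w_i}\partial_{w_i'})$. If $P_1$ and
      $P_2$ are stable, then $P_1(\partial)P_2$ is stable or zero
      (\cite[Proposition~2.2]{LS}).
    \item Set all the $w_i$ and $w_i'$ to $0$. The result is stable or zero, by
      Hurwitz's theorem.
  \end{enumerate}
  Applied to $P$, they produce a positive multiple of $H(zz')$, where
  $H(x)=(1+x)^nK_nf\big(\frac{1-x}{1+x}\big)$. This polynomial is not zero, so it is
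  stable. Every $x\notin(-\infty,0]$ is the square of a number with positive real
  part. The zeros of $H$ are therefore real, and so are those of $K_nf$.
\end{proof}

\begin{proof}[Proof of the second part of Fact~\ref{fact:bessel}]
  Bessel's equation gives $\rho'+\rho^2+(N-1)\rho/r=1$, where here $\rho=\rho(r)$.
  Differentiating twice,
  \[
    \rho'''+\Big(\frac{N-1}r+2\rho\Big)\rho''
    =-2\rho'^2+\frac{2(N-1)}{r^2}\Big(\rho'-\frac\rho r\Big).
  \]
  We have $\rho''<0$ just to the right of $0$. Suppose that $\rho''$ has a first
  positive zero $r_0$. Then $0<\rho'(r_0)\leq\rho(r_0)/r_0$, because $\rho'$ is a
  variance and $\rho$ is concave on $[0,r_0]$. Hence $\rho'''(r_0)<0$, which is
  impossible at a first zero.
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:lorenz}]
  Put $Y=\widehat\xi$ and $Y'=\widehat{\phi(\xi)}$. The ratio $\phi(x)/x$ decreases
  from $1$ to $0$, so it equals $\Et[\phi(\xi)]/\Et[\xi]$ at some $x_0>0$. Let
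  $y_0=x_0/\Et[\xi]$. Then $Y\geq Y'\geq y_0$ on $\{\xi\geq x_0\}$, and
  $Y\leq Y'\leq y_0$ on $\{\xi\leq x_0\}$. If $b$ is a subgradient at $y_0$ of the
  convex function $\Psi$, it follows that $\Psi(Y)\geq\Psi(Y')+b(Y-Y')$. Taking
  expectations ends the proof, since $\Et[Y]=\Et[Y']$.
\end{proof}

\end{document}
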